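\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\acr{\alpha_{\mathrm{cr}}}
\def\cR{\mathcal R}
\def\cS{\mathcal S}

\begin{document}
\title[Limiting behavior and overturning of solitary waves]
{Limiting behavior and overturning of steady solitary water waves with general vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the global branch of two-dimensional solitary gravity waves that bifurcates from a unidirectional shear flow. For every Lipschitz vorticity function we prove that either the crest approaches stagnation along the branch or the Froude number is unbounded. No sign, monotonicity or conjugate-flow hypothesis is needed, the alternative of a degenerating conformal map is eliminated, and both remaining alternatives occur. For analytic vorticity functions the branch is a curve. We then prove that solitary branches do overturn. They contain overhanging waves for the vorticity function $\gamma(\psi)=-k^2\psi$ with $k$ large, and for every sufficiently strong adverse current of constant vorticity. The proofs rest on the balance of momentum and use no computer assistance.
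\end{abstract}

\maketitle

\section{Introduction}

The theory of steady water waves of large amplitude goes back to Stokes \cite{sto}, who expected a family of waves growing out of a uniform stream to end in a wave whose crest is a stagnation point. Small irrotational solitary waves were found by Friedrichs and Hyers \cite{fh}. Amick and Toland \cite{at} continued them to a connected set that reaches stagnation, and the corner of the limiting wave was determined in \cite{aft}. All of these waves are graphs.

Vorticity makes the picture less clear. Small rotational solitary waves were constructed in \cite{gw,hur}. Following the periodic theory of Constantin and Strauss \cite{cs}, Wheeler \cite{w13} obtained continua of large ones, and by \cite{w15,cww} the horizontal velocity comes arbitrarily close to zero along them. The hodograph variables of these papers break down at that moment, so they cannot follow the branch once an eddy forms or the surface turns over. For favorable vorticity, extreme waves are the subject of \cite{kl} and of the recent preprint \cite{ext}.

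Conformal variables remove this obstruction, as was shown for periodic waves in \cite{csv,ww}. For constant vorticity, Haziot and Wheeler \cite{hw} constructed a curve of solitary waves along which the crest approaches stagnation, or the Froude number $F$ blows up, or the conformal map degenerates. The work closest to ours is that of Chu, Wang and Zhang \cite{cwz}. They treat analytic vorticity functions $\gamma$ that satisfy $\gamma\le0$, $\gamma'\le0$ and a condition $(H_{\rm cf})$ forbidding counter-currents in conjugate flows. Their main theorem says that $F$ blows up or the derivative of the conformal map tends to zero or to infinity. These curves are allowed to overhang, but are not shown to do so. Overturning at large constant vorticity has long been seen numerically \cite{tp,vb}. For periodic waves it was proved near explicit solutions in \cite{huw,gon}, and on a global branch of finite depth, with computer assistance, by Cadiot and Haziot \cite{ch}. D\'avila, del Pino, Musso and Wheeler \cite{dpmw} built overhanging solitary waves by gluing, without connecting them to a branch that starts from a shear flow.

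In this paper we remove the hypotheses of \cite{cwz}, reduce the alternatives to two physical ones, and prove that overturning takes place. Let $q$ be the speed of the fluid at the crest. For an arbitrary analytic $\gamma$ we show that $\min\{q,1/F,1/\|\psi\|_{C^0}\}\to0$ along the curve, where $\psi$ is the stream function. Under the mild condition \eqref{G} this becomes
\begin{equation}\label{dich}
\min\{q,\ 1/F\}\to0
\end{equation}
(Theorem \ref{main}). This is new even for constant vorticity. For every globally Lipschitz $\gamma$, and hence for every unidirectional shear flow of class $C^{1,1}$, the same dichotomy holds on a connected set with no further assumption (Theorem \ref{lip}). Neither term in \eqref{dich} can be deleted (Theorem \ref{both}). Finally, the curve contains overhanging waves when $\gamma(\psi)=-k^2\psi$ with $k$ large (Theorem \ref{affine}). So does the branch on a fixed current of large constant vorticity (Theorem \ref{const}), as the computations in \cite{tp,vb} predict.

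Three ideas are involved. The vertical balance of momentum gives a Poincar\'e inequality in the fluid, which controls the conformal map. An exact cubic formula for the flow force excludes bores for every vorticity. The two momentum balances together forbid tall non-overhanging waves when gravity is weak. Some questions remain. We do not know whether \eqref{G} can be dropped for analytic $\gamma$ of superlinear growth. Our thresholds for overturning are not explicit, we do not decide how the overturning branches end, and we do not construct a limiting wave when $q\to0$.

The paper is organized as follows. Section 2 contains the equations and the results that we take from \cite{cwz}. Section 3 treats the nodal property, and Section 4 the flow force and the Froude number. Uniform regularity and compactness are proved in Section 5, the global theorems in Section 6, and overturning in Section 7.

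We fix $\beta\in(0,1)$. The space $C_b^{k+\beta}$ consists of functions with finite H\"older norm, and $C_0^k$ of functions that vanish at infinity with their derivatives up to order $k$. The disc with center $p$ and radius $\rho$ is $\mathcal B_\rho(p)$. Positive constants $c,C$ may change from line to line.

\section{Governing equations and reformulations}

\subsection{Governing equations}
We scale the asymptotic depth and the mass flux to one, as in \cite{cwz}. The fluid domain $\Omega$ lies between the bed $Y=0$ and the free surface $\cS$. The velocity is $(U,V)=(\Psi_Y,-\Psi_X)$, where
\begin{equation}\label{phys}
\begin{gathered}
\Delta\Psi=-\gamma(\Psi)\ \text{ in }\Omega,\qquad \Psi=0\ \text{ on }Y=0,\\
\Psi=1,\quad |\nabla\Psi|^2=\mu-2\alpha(Y-1)\ \text{ on }\cS .
\end{gathered}
\end{equation}
Here $\gamma:\R\to\R$ is locally Lipschitz. At infinity the flow tends to a laminar flow $\psi_0$, which is always assumed to be unidirectional:
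\begin{equation}\label{uni}
\psi_0''=-\gamma(\psi_0),\quad\psi_0(0)=0,\quad\psi_0(1)=1,\quad\psi_0'>0\text{ on }[0,1],\quad\mu=\psi_0'(1)^2 .
\end{equation}
The parameter is the rescaled gravity $\alpha>0$, and $F=\sqrt{\mu/\alpha}$. Put
\[
E(s)=\mu+2\int_s^1\gamma(t)\,dt,\qquad E_*=\min_{[0,1]}E .
\]
Then $E(\psi_0)=\psi_0'^2$, so that $E_*>0$ and
\begin{equation}\label{quad}
\int_0^1E^{-1/2}\,ds=1,\qquad \frac1\acr:=\int_0^1\frac{dy}{\psi_0'^2}=\int_0^1E^{-3/2}\,ds .
\end{equation}
The pressure $P=\frac12E(\Psi)-\frac12|\nabla\Psi|^2-\alpha(Y-1)$ vanishes on $\cS$, and
\begin{equation}\label{mom}
(P+U^2)_X+(UV)_Y=0,\qquad (UV)_X+(P+V^2)_Y=-\alpha .
\end{equation}
Since $\cS$ is a streamline on which $P=0$, it contributes no boundary term when \eqref{mom} is integrated.

\subsection{Conformal mapping}
Let $\cR=\R\times(0,1)$, with top $\Gamma$ and bottom $B$, and write $z=x+iy$. A superscript $+$ denotes the part of a set where $x>0$. Let $H=\xi+i\eta$ be holomorphic in $\cR$ with $H(0)=0$, and let $\psi=\Psi\circ H$. Then $H'=\eta_y+i\eta_x$, and \eqref{phys} becomes
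\begin{equation}\label{conf}
\begin{cases}
\Delta\psi=-\gamma(\psi)|H'|^2,\quad\Delta\eta=0&\text{in }\cR,\\
\psi=1,\quad\psi_y=\sqrt{\mu-2\alpha(\eta-1)}\,|H'|&\text{on }\Gamma,\\
\psi=\eta=0&\text{on }B.
\end{cases}
\end{equation}
By a \emph{solution} we mean a triple $(\psi,\eta,\alpha)$ satisfying \eqref{conf}, where $\psi,\eta\in C_b^{2+\beta}(\overline\cR)$ are even in $x$, $(\psi-\psi_0,\eta-y)\in C_0^2$, and
\[
\sigma:=\inf_{\cR}\,(\mu-2\alpha(\eta-1))|H'|^2>0 .
\]
It is \emph{trivial} if $(\psi,\eta)=(\psi_0,y)$. The critical laminar flow $(\psi_0,y,\acr)$ is denoted by $o$. The height of the crest and the speed there are
\[
h=\eta(0,1),\qquad q=\sqrt{\mu-2\alpha(h-1)} .
\]

\subsection{The analytic curve}
Let $\gamma$ be real-analytic, and put $\phi=\psi-\psi_0$ and $w=\eta|_\Gamma-1$. Let $\mathcal X$ be the space of even pairs $(\phi,w)$ of class $C_b^{3+\beta}\cap C_0^2$ with $\phi=0$ on $\partial\cR$. Let $\mathcal U\subset\mathcal X\times\R$ be the open set where $0<\alpha<\acr$ and $\sigma>0$. The solutions in $\mathcal U$ are the zeros of the analytic map
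\[
\mathcal F(\phi,w,\alpha)=\Big(\phi-\mathcal A,\ \big[\tfrac12(\mathcal A_y+\sqrt\mu)^2-(\tfrac\mu2-\alpha w)|\nabla\eta|^2\big]_\Gamma\Big).
\]
Here $\eta$ is the harmonic function determined by $w$, and $\Delta\mathcal A=\gamma(\psi_0)-\gamma(\psi)|\nabla\eta|^2$ with $\mathcal A=0$ on $\partial\cR$. The target consists of the even pairs in $(C_b^{3+\beta}\cap C^2_0)(\overline\cR)\times(C_b^{2+\beta}\cap C_0^1)(\Gamma)$ whose first component vanishes on $\partial\cR$. The following facts require nothing of $\gamma$ beyond analyticity and \eqref{uni}.

\begin{theorem}[{\cite[Lemmas 3.6, 3.7, Theorems 4.3, 7.2]{cwz}}]\label{known}\leavevmode
\begin{enumerate}
\item[(a)] $\mathcal F_{(\phi,w)}$ is semi-Fredholm on $\mathcal U$, and invertible at the trivial solutions in $\mathcal U$.
\item[(b)] There is a continuous curve $\mathscr C_{\rm loc}$ of solutions with $\eta_x<0$ in $\cR^+\cup\Gamma^+$, parameterized by $0<\acr-\alpha\ll1$ and tending to $o$. On it $\mathcal F_{(\phi,w)}$ is invertible. It contains every solution in $\mathcal U$ near $o$ with this sign of $\eta_x$.
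\item[(c)] $\mathscr C_{\rm loc}$ lies in a continuous curve $\mathscr C\subset\mathcal U$ of solutions, parameterized by $s\in(0,\infty)$, which has local analytic reparameterizations and stays outside $\mathscr C_{\rm loc}$ for large $s$. Put $N(s)=\|(\phi,w)\|_{\mathcal X}+\sigma^{-1}+\alpha^{-1}+(\acr-\alpha)^{-1}$. Either $N(s)\to\infty$ as $s\to\infty$, or there are $s_n\to\infty$ with $N(s_n)$ bounded along which no subsequence of $(\phi,w)$ converges in $\mathcal X$.
\end{enumerate}
\end{theorem}

\section{Velocity Fields and Nodal Properties}

Let $(u,v)$ be the velocity in the conformal variables, so that $v=(\psi_y\eta_x-\psi_x\eta_y)/|H'|^2$. On $\Gamma$ we have $v=\psi_y\eta_x/|H'|^2$ and $u=\psi_y\xi_x/|H'|^2$. Differentiating the Bernoulli condition and using $u_x+v_y=-\gamma(\psi)\eta_x$, we find
\begin{equation}\label{veq}
\Delta v+\gamma'(\psi)|H'|^2v=0\ \text{ in }\cR,\qquad
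uv_y-vv_x=\frac{(\alpha-\gamma(1)u)|H'|^2}{\psi_y}\,v\ \text{ on }\Gamma .
\end{equation}
Also $v=0$ on $B$ and on $x=0$. If $\gamma$ is only Lipschitz, the first equation holds almost everywhere with a bounded coefficient, and $v\in W^{2,p}_{\rm loc}$ for all finite $p$. We call a solution a \emph{monotone wave} if $v<0$ in $\cR^+\cup\Gamma^+$. The arguments of this section follow \cite{hw,cwz}; the point is that they need no sign of $\gamma'$.

\begin{lemma}\label{geom}
For a monotone wave, $\eta_x<0$ in $\cR^+\cup\Gamma^+$, $\eta\ge y$, $|\arg H'|<\pi$, and
\begin{equation}\label{harn}
|H'|\ge(1-y)^2/4 .
\end{equation}
The map $H$ is injective on $\overline\cR$, and for some positive function $\ell$,
\[
\Omega=\{0<Y\le1\}\cup\{1<Y<h,\ |X|<\ell(Y)\}.
\]
Moreover $\Psi<1$ in $\Omega$, and the speed on $\cS$ lies between $q$ and $\sqrt\mu$.
\end{lemma}
\begin{proof}
The harmonic function $\eta_x$ is negative on $\Gamma^+$, and hence in $\cR^+$. So $w>0$, $\eta\ge y$, and $H'\ge1$ on $B$. On $x=0$ the derivative $H'$ is real and nonzero, hence positive. After reflection in $B$, therefore, $\sqrt{H'}$ has positive real part in $|y|<1$. Harnack's inequality in the unit disc centered at $(x,0)$ gives \eqref{harn}.

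On the convex set $\cR^+\cup\Gamma^+$ we have $\operatorname{Im}H'<0$, so $H$ is injective there. Since $\xi_y=-\eta_x>0$ and $\xi(x,0)>0$, the image lies in the open first quadrant. Symmetry, and the positivity of $H'$ on $B$ and on $x=0$, give injectivity on $\overline\cR$. The height decreases strictly from $h$ to $1$ along $H(\Gamma^+)$, which gives the form of $\Omega$ and the range of the speed. Finally, $\Psi$ increases strictly along each horizontal line in $X>0$, up to the value $1$ or $\psi_0(Y)$.
\end{proof}

\begin{lemma}[Closed condition]\label{closed}
A solution with $v\le0$ in $\cR^+$ is trivial or a monotone wave.
\end{lemma}
\begin{proof}
If $v\equiv0$, then $\eta=y$ and $\psi_x=0$, so the solution is trivial. Otherwise $v<0$ in $\cR^+$ by the strong maximum principle, which for functions of one sign needs no sign of the coefficient. At a zero of $v$ on $\Gamma^+$ we would have $u\ne0$, so $v_y=0$ by \eqref{veq}. This contradicts Hopf's lemma.
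\end{proof}

\begin{lemma}[Open condition]\label{open}
Let $\gamma$ be analytic. The solutions on $\mathscr C_{\rm loc}$ near $o$ are monotone waves, and the monotone waves form a relatively open subset of the solutions in $\mathcal U$. When $\gamma$ is constant, this openness persists if $\gamma$ is also allowed to vary.
\end{lemma}
\begin{proof}
Fix $\alpha<\acr$ and put $\tilde\alpha=\alpha/\mu-\gamma(1)/\sqrt\mu$. For small $\epsilon>0$, the function $b_0=\psi_0'\,(\epsilon+\int_0^y\psi_0'^{-2})$ is positive on $[0,1]$, solves $b_0''+\gamma'(\psi_0)b_0=0$, and satisfies
\[
\frac{b_0'(1)}{b_0(1)}=-\frac{\gamma(1)}{\sqrt\mu}+\frac1{\mu(\epsilon+1/\acr)}>\tilde\alpha .
\]
Perturbing the equation, we obtain $b>0$ with $b''+\gamma'(\psi_0)b<0$ on $[0,1]$ and $b'(1)>\tilde\alpha b(1)$. Wherever a solution is $C^1$-close to the laminar flow, $v/b$ solves an elliptic equation with negative zeroth-order coefficient, and so has no positive interior maximum. For small waves on $\mathscr C_{\rm loc}$ this applies in all of $\cR^+$, with one fixed $b$. As $v<0$ on $\Gamma^+$, these waves are monotone.

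Now take a monotone wave in $\mathcal U$. Hopf's lemma gives $v_x<0$ on $\{0\}\times(0,1)$ and $v_y<0$ on $B^+$. Serrin's corner lemma \cite{serrin} says that the first and second derivatives of $v$ cannot all vanish at a corner of $\cR^+$. Hence $v_{xy}(0,0)<0$. If $v_x(0,1)=0$, then the $x$-derivative of the boundary condition in \eqref{veq} gives $v_{xy}(0,1)=0$, and all these derivatives vanish. So $v_x(0,1)<0$. For any fixed $M$, nearby solutions therefore satisfy $v\le0$ on $0\le x\le M$.

If $M$ is large, then for these solutions $v/b$ has no positive interior maximum in $x>M$. At a positive maximum on $\Gamma$ we would have $v_x=0$ and $v_y/v\ge b'(1)/b(1)$, whereas \eqref{veq} makes $v_y/v$ close to $\tilde\alpha$. Thus $v\le0$ in $\cR^+$, and Lemma \ref{closed} applies.
\end{proof}

\begin{lemma}\label{pos}
Let $\mathscr K$ be a connected set consisting of $o$ and of monotone waves. If $\gamma(s_0)\ge0$ for some $s_0\le0$, then $\psi>s_0$ in $\cR$ throughout $\mathscr K$.
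\end{lemma}
\begin{proof}
The subset where $\psi\ge s_0$ is closed and contains $o$. On it $\Delta(\psi-s_0)\le C(\psi-s_0)$. So $\psi>s_0$ in $\cR$, and $\psi_y>0$ on $B$ if $s_0=0$. Since also $\psi_0'>0$, the subset is open.
\end{proof}

\section{Flow Forces and Bounds of the Froude Number}

By \eqref{mom}, the flow force $S=\int(P+U^2)\,dY-UV\,dX$, taken along the image of a segment $x=\text{const}$, does not depend on $x$. Evaluating it at infinity and on the axis $X=0$, we find for a monotone wave that
\begin{equation}\label{S0}
S_0(\alpha):=\int_0^1\sqrt E\,ds+\frac\alpha2
=\int_0^h\Big(\tfrac12\Psi_Y^2+\tfrac12E(\Psi)-\alpha(Y-1)\Big)\Big|_{X=0}dY .
\end{equation}
The use of the flow force to exclude bores comes from \cite{cww,hw}. The next lemma, which resembles the classical formula for the loss in a hydraulic jump, makes $(H_{\rm cf})$ unnecessary.

\begin{lemma}\label{conj}
Let $\alpha>0$, and let $\Psi(Y)$ be a laminar solution of \eqref{phys} of depth $d>1$, with any number of counter-currents. Then $E(\Psi)>\Psi_Y^2$, and its flow force satisfies
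\[
S-S_0(\alpha)=\int_0^d\frac{\big(\sqrt{E(\Psi)}-\Psi_Y\big)^3}{4\sqrt{E(\Psi)}}\,dY>0 .
\]
\end{lemma}
\begin{proof}
Put $e=2\alpha(d-1)>0$. The first integral of the equation is $\Psi_Y^2=E(\Psi)-e$. Hence $P=\alpha(d-Y)$ and $S=\int_0^d\Psi_Y^2\,dY+\alpha d^2/2$. Expanding the cube gives
\[
\frac{(\sqrt E-\Psi_Y)^3}{4\sqrt E}=\Psi_Y^2+\frac e4-\Big(\sqrt E-\frac e{4\sqrt E}\Big)\Psi_Y .
\]
The last term is an exact derivative. By \eqref{quad}, the integral of the right side is $\int_0^d\Psi_Y^2\,dY-\int_0^1\sqrt E\,ds+e(d+1)/4=S-S_0(\alpha)$.
\end{proof}

The multiplier in the next proof is due to Wheeler \cite{w15}, and its use on the tail alone to \cite[Proposition 6.7]{cwz}.

\begin{lemma}\label{super}
Every monotone wave has $\alpha<\acr$.
\end{lemma}
\begin{proof}
For large $X$ we have $U>0$, so we may use $(X,p)$ with $p=\Psi\in[0,1]$ as coordinates. The equation becomes $2V_X=(U^2+V^2-E(p))_p$. The elevation of the surface is $W=\int_0^1(U^{-1}-E^{-1/2})\,dp>0$. Let $J(p)=\int_0^pE^{-3/2}$ and $I(X)=\int_0^1VJ\,dp$. Integrating by parts and using $(t^2-1)/2\ge1-1/t$ with $t=U/\sqrt E$, we get
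\[
I'=-\frac{\alpha}{\acr}W-\int_0^1\frac{U^2+V^2-E}{2E^{3/2}}\,dp\le\Big(1-\frac\alpha\acr\Big)W .
\]
If $\alpha\ge\acr$, then $I$ is negative and nonincreasing, although it tends to zero.
\end{proof}

\begin{lemma}\label{axis}
If a monotone wave has $\Psi>0$ in $\Omega$ and $2\alpha(h-1)<E_*$, then
\begin{equation}\label{axisineq}
h-1\le\int_0^1\Big[\big(E-2\alpha(h-1)\big)^{-1/2}-E^{-1/2}\Big]ds .
\end{equation}
Consequently, for fixed $\gamma$, monotone waves with $\Psi_n>0$ and $\alpha_n\to0$ satisfy $\liminf2\alpha_n(h_n-1)\ge E_*$.
\end{lemma}
\begin{proof}
On the axis $\Psi_{XX}\ge0$, so $\Psi_{YY}\le-\gamma(\Psi)$. Thus $\Psi_Y^2-E(\Psi)$ is nonincreasing in $Y$ wherever $\Psi_Y>0$. At the crest it equals $-2\alpha(h-1)$, and $\Psi_Y=q>0$. Descending from the crest, we conclude that $\Psi_Y\ge(E(\Psi)-2\alpha(h-1))^{1/2}>0$ all the way to the bed. Integration gives \eqref{axisineq}. If $2\alpha(h-1)\le E_*-\epsilon$, the right side of \eqref{axisineq} is at most $C_\epsilon\alpha(h-1)$, which forces $\alpha\ge1/C_\epsilon$.
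\end{proof}

\section{Uniform Regularity and Compactness}

We write $\Theta=1-\Psi>0$ and $\theta=1-\psi$. For $z_0\in\Gamma$, let $D_r=\cR\cap\mathcal B_r(z_0)$.

\begin{theorem}\label{reg}
Consider a monotone wave with $\alpha,q\ge\delta$ and $\psi\ge-1/\delta$. Suppose that $\alpha$, $\mu$ and $\|\gamma\|_{C^{0,1}[-1/\delta,1]}$ are at most $1/\delta$. Then for each $\beta'\in(0,1)$,
\[
C^{-1}\le|H'|\le C,\qquad\|(\psi,\eta)\|_{C^{2+\beta'}}\le C,
\]
where $C$ depends only on $\delta$ and $\beta'$. The $C^{3+\beta'}$ norm is bounded in terms of $\delta$, $\beta'$ and $\|\gamma\|_{C^2[-1/\delta,1]}$.
\end{theorem}
\begin{proof}
\emph{Step 1: the velocity and the pressure are bounded.} Both $\Theta$ and $\Delta\Theta$ are bounded. At a point within distance $1/2$ of $\cS$, apply Lemma \ref{grad}(i) in the largest disc about that point contained in $\Omega$. This disc touches $\cS$, where the speed is at most $\sqrt\mu$. At all other points use the gradient estimate in the interior or at the flat bed. Thus $|\nabla\Psi|\le C$, and so $|P|\le C$.

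\emph{Step 2: a Poincar\'e inequality.} Let $\chi$ be a Lipschitz function of bounded support that vanishes on the bed. It need not vanish on $\cS$. Multiplying the second equation of \eqref{mom} by $\chi^2$ gives
\[
\alpha\iint_\Omega\chi^2=2\iint_\Omega\chi\,(UV,\,P+V^2)\cdot\nabla\chi\le C\|\chi\|_{L^2(\Omega)}\|\nabla\chi\|_{L^2(\Omega)} .
\]
The Dirichlet integral is conformally invariant, so $\iint_\cR\chi^2|H'|^2\le C\iint_\cR|\nabla\chi|^2$. Take $\chi=1$ in $D_r$, $\chi=\log|z-z_0|/\log r$ in $D_1\setminus D_r$, and $\chi=0$ elsewhere. Then
\begin{equation}\label{area}
\iint_{D_r}|H'|^2\le\frac C{\log(1/r)},\qquad0<r\le\tfrac12 .
\end{equation}

\emph{Step 3: the upper bound.} Let $\Lambda=\sup_\cR|H'|$. By reflection in $B$ and the maximum principle, $\Lambda=\sup_\Gamma|H'|$. Reflect $\theta$ oddly in $\Gamma$ and subtract a Newtonian potential. With the Bernoulli condition this gives
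\[
\delta|H'(z_0)|\le|\nabla\theta(z_0)|\le C+C\iint_{D_{1/2}}\frac{|H'|^2}{|z-z_0|} .
\]
Split the integral at the radii $\epsilon/\Lambda$ and $r$. Use $|H'|\le\Lambda$ on the innermost part and \eqref{area} on the others. Taking the supremum over $z_0$, we obtain
\[
\Lambda\le C\Big(1+\epsilon\Lambda+\frac{\Lambda}{\epsilon\log(1/r)}+\frac1r\Big).
\]
Choosing first $\epsilon$ and then $r$ small gives $\Lambda\le C$.

\emph{Step 4: the lower bound.} Let $\nu=\psi_y(z_0)>0$, and suppose $\nu<1$. By Lemma \ref{grad}(ii),
\begin{equation}\label{iter}
|H'(z)|\le C\Big(\nu+|z-z_0|\sup_{D_{2|z-z_0|}}|H'|^2\Big)\qquad\text{for }z\in\Gamma,\ |z-z_0|\le\tfrac12 .
\end{equation}
For $\tau>0$ and $z\in\overline\cR$ we have $|z-z_0-i\tau|\ge\max\{\tau,|z-z_0|\}$. By \eqref{iter} and Step 3, the bounded holomorphic function $H'/(z-z_0-i\nu)$ is bounded by $C$ on $\partial\cR$, and hence in $\cR$. So $|H'|\le C(\nu+|z-z_0|)$. Inserting this in \eqref{iter}, we see in the same way that $H'/(z-z_0-i\nu^{1/3})^3$ is bounded by $C$. At $z=z_0-i\nu^{1/3}$ this and \eqref{harn} give $\nu^{2/3}/4\le C\nu$. Therefore $\psi_y\ge c$ on $\Gamma$, and $|H'|\ge c/\sqrt\mu$ there. The same bound holds in $\cR$, because $\log|H'|$ is bounded, harmonic and even in $y$.

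\emph{Step 5: higher derivatives.} Since $\Delta\psi$ is bounded, $\psi$ is bounded in $C^{1+\beta'}$. On $\Gamma$,
\[
\log|H'|=\log\psi_y-\tfrac12\log(\mu-2\alpha(\eta-1)),
\]
and the right side is now bounded in $C^{\beta'}$. Hence $\log|H'|$ and its conjugate $\arg H'$ are bounded in $C^{\beta'}(\overline\cR)$. Schauder estimates \cite{gt} then bound $\psi$ in $C^{2+\beta'}$, and the same identity bounds $H'$ in $C^{1+\beta'}$. If $\gamma\in C^2$, the argument can be repeated once more.
\end{proof}

Step 2 is where gravity enters: a thin neck cannot carry the weight of the fluid above it. This agrees with \cite{dpmw}, where the width of the neck is proportional to gravity. The lower bound on $\alpha$ is not used again after Step 2.

\begin{lemma}\label{sup}
If $|\gamma(s)|\le L(1+|s|)$ for $s\le1$, then every monotone wave with $h,\mu\le L$ satisfies $\psi\ge-C(L)$.
\end{lemma}
\begin{proof}
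We may assume that $M=\sup\Theta\ge2$. It is then attained at an interior point $p$ of the axis. The function $f=1+\Theta$ satisfies $|\Delta f|\le Cf$. Comparison in the strip $0<Y<1$ gives $\Theta\le1+CMY$, so $p$ has height at least $c$.

Let $\rho=\operatorname{dist}(p,\partial\Omega)\le h$. If $\mathcal B_\rho(p)$ touches $\cS$, put $p'=p$. Otherwise $\rho\ge c$, and we slide the disc upward until it first touches $\cS$; let $p'$ be its center. A bounded number of applications of Harnack's inequality gives $f\ge cM$ on $\mathcal B_{\rho/2}(p')$. In the annulus $\mathcal B_\rho(p')\setminus\mathcal B_{\rho/2}(p')$, compare $f$ with the radial solution of $\Delta f_1=Cf_1$ that equals $cM$ on the inner circle and $1$ on the outer one. At the point of contact with $\cS$ we obtain $\sqrt\mu\ge|\nabla f|\ge(c'M-C')/\rho$.
\end{proof}

\begin{prop}\label{cpt}
Let $(\gamma_n,\mu_n)$ and $(\gamma,\mu)$ satisfy \eqref{uni}. Suppose that $\mu_n\to\mu$, and that $\gamma_n\to\gamma$ locally uniformly with locally bounded Lipschitz constants. Let $(\psi_n,\eta_n,\alpha_n)$ be corresponding monotone waves with $\alpha_n,q_n\ge\delta$ and $\psi_n\ge-1/\delta$. Then a subsequence converges in $C_b^{2+\beta}$, either to a monotone wave or to $o$. If $\gamma_n$ is bounded in $C^2_{\rm loc}$, the convergence holds in $C_b^{3+\beta}$.
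\end{prop}
\begin{proof}
By Lemma \ref{super} we may assume $\alpha_n\to\alpha\in(0,\acr]$, and Theorem \ref{reg} applies. Let $(\psi,\eta)$ be any $C^2_{\rm loc}$ limit of translates $(\psi_n,\eta_n)(\cdot+x_n,\cdot)$ with $x_n\to+\infty$. It solves \eqref{conf}, has flow force $S_0(\alpha)$, and satisfies $\eta\ge y$, $\eta_x\le0$ and $v\le0$ in all of $\cR$. We claim that it is trivial.

Let $d=\lim_{x\to-\infty}\eta(x,1)\ge1$. Translating towards $-\infty$ gives a solution of \eqref{conf} with $\eta=dy$, for which $\psi_x=-vd\ge0$. Translating once more gives a laminar flow of depth $d$ and flow force $S_0(\alpha)$. By Lemma \ref{conj}, $d=1$. So our original limit has $\eta\equiv y$ and $\psi_x\ge0$. Its limits as $x\to\pm\infty$ solve the laminar equation with $\psi(1)=1$ and $\psi_y(1)=\sqrt\mu$. Both therefore equal $\psi_0$, and the claim follows.

The claim shows that a locally convergent subsequence of the waves converges uniformly, and that its limit tends to $(\psi_0,y)$ at infinity. Interpolation with Theorem \ref{reg}, for $\beta'>\beta$, gives convergence in the stated norms. By Lemma \ref{closed} the limit is a monotone wave or is trivial. If it is trivial, then $\psi_n>0$ for large $n$, and $h_n\to1$. Dividing \eqref{axisineq} by $h_n-1$ and passing to the limit gives $1\le\alpha/\acr$. So the limit is $o$.
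\end{proof}

\section{Global Continuum and Main Results}

The following condition concerns only the values of $\gamma$ inside eddies, and it holds for every globally Lipschitz function:
\begin{equation}\label{G}\tag{G}
\gamma(s_0)\ge0\ \text{ for some }s_0\le0,\qquad\text{or}\qquad\liminf_{s\to-\infty}\frac{\gamma(s)}{|s|}>-\infty .
\end{equation}

\begin{theorem}\label{main}
Let $\gamma$ be any real-analytic function, with a laminar flow satisfying \eqref{uni}. Then the curve $\mathscr C$ consists of monotone waves. They are symmetric waves of elevation whose surfaces do not intersect themselves, and
\[
\min\Big\{q(s),\ \frac1{F(s)},\ \frac1{\|\psi(s)\|_{C^0}}\Big\}\to0\qquad\text{as }s\to\infty .
\]
If \eqref{G} holds, then $\min\{q(s),1/F(s)\}\to0$.
\end{theorem}
\begin{proof}
The set of $s$ for which the solution is a monotone wave is nonempty and open by Lemma \ref{open}. It is closed by Proposition \ref{cpt}, since $o\notin\mathcal U$. So it is all of $(0,\infty)$, and Lemma \ref{geom} applies.

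A sequence with $N(s_n)$ bounded satisfies the hypotheses of Proposition \ref{cpt}, so it has a subsequence converging in $\mathcal X$. By Theorem \ref{known}(c), $N(s)\to\infty$. Suppose that the displayed minimum is bounded below along some $s_n\to\infty$. By Proposition \ref{cpt}, a subsequence converges to a monotone wave or to $o$. In the first case the limit lies in $\mathcal U$ by Lemma \ref{super}, so $N$ is bounded along the subsequence. In the second case the waves eventually lie on $\mathscr C_{\rm loc}$, by Theorem \ref{known}(b). Both conclusions are impossible.

If the first condition in \eqref{G} holds, then $\psi$ is bounded on $\mathscr C$ by Lemma \ref{pos}. If only the second holds, then $|\gamma(s)|\le L(1+|s|)$ for $s\le1$. Since $h\le1+F^2/2$, Lemma \ref{sup} bounds $\psi$ whenever $F$ is bounded.
\end{proof}

\begin{remark}
Suppose, as in \cite{cwz}, that $\gamma\le0$ and $\gamma'\le0$ on the range attained along $\mathscr C$. Either this range is bounded, or $\gamma$ is bounded on $(-\infty,0]$ and \eqref{G} holds. In both cases \eqref{dich} follows. Moreover $\psi-y$ is subharmonic, so $\psi_y\ge1$ on $\Gamma$ and $|H'|\ge1/q$ at the crest. Thus Theorem \ref{main} contains the main theorem of \cite{cwz}.
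\end{remark}

A positive upstream profile of class $C^{1,1}$ determines a Lipschitz function $\gamma$ on $[0,1]$. The next theorem applies to each of its Lipschitz extensions.

\begin{theorem}\label{lip}
Let $\gamma$ be globally Lipschitz, with a laminar flow satisfying \eqref{uni}. Then there is a set $\mathscr K$, connected in $C_b^{2+\beta}\times C_b^{2+\beta}\times\R$ and consisting of $o$ and of monotone waves, such that $\inf_{\mathscr K}\min\{q,1/F\}=0$.
\end{theorem}
\begin{proof}
Convolution with Gaussians gives analytic functions $\gamma_n\to\gamma$, uniformly and with no larger Lipschitz constant. Choose $\mu_n\to\mu$ so that the first identity in \eqref{quad} holds for $(\gamma_n,\mu_n)$. Then \eqref{uni} holds, and the critical flows $o_n$ tend to $o$. Fix a small $\delta>0$. By Theorem \ref{main} there is a path of monotone waves for $\gamma_n$ that starts from $o_n$, satisfies $\min\{q,\alpha\}\ge\delta$, and ends where equality holds. By Lemma \ref{sup} and Proposition \ref{cpt}, the union of these paths is precompact. A subsequence of them therefore converges in the Hausdorff metric to a compact connected set $\mathscr K_\delta$. This set consists of $o$ and of monotone waves for $\gamma$, and it contains a wave with $\min\{q,\alpha\}=\delta$. Take $\mathscr K=\bigcup_\delta\mathscr K_\delta$.
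\end{proof}

We next show that both alternatives occur. Part (a) below includes all favorable vorticities, that is, $\gamma\ge0$ on $[0,1]$. We claim no novelty in that case; see \cite{w15,kl,ext}.

\begin{theorem}\label{both}\leavevmode
\begin{enumerate}
\item[(a)] If $\gamma$ is analytic, $\gamma(0)\ge0$ and $2E_*>\mu$, then $F$ is bounded on $\mathscr C$ and $q(s)\to0$.
\item[(b)] If $\gamma>-2$ is a constant sufficiently close to $-2$, then $q\ge1$ on $\mathscr C$ and $F(s)\to\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) By Lemma \ref{pos}, $0<\Psi<1$. Since $2\alpha(h-1)<\mu$, \eqref{S0} gives
\[
S_0(\acr)\ge\int_1^h\Big(\frac{E_*}2-\alpha(Y-1)\Big)dY\ge\frac{h-1}4\,(2E_*-\mu).
\]
So $h$ is bounded, and $\alpha$ is bounded below by Lemma \ref{axis}. Now apply Theorem \ref{main}.

(b) For constant $\gamma$ we have $\mu=(1-\gamma/2)^2$ and $\acr=1-\gamma^2/4$. Let $-2<\gamma<-1$, and consider a monotone wave with $h\le1+\epsilon\le3/2$. Then $q\ge1$. The maximum principle gives $\Theta\le1-Y/h+|\gamma|Y(h-Y)/2\le3(h-Y)$, and so $\theta\le3(\epsilon+1-y)$. With $\Lambda=\sup|H'|\ge1$, the gradient estimate in $D_r$ yields $\Lambda\le C(\epsilon/r+1+r\Lambda^2)$. Take $r=\sqrt\epsilon/\Lambda$, and fix $\epsilon$ so small that this gives $\Lambda\le C$. Steps 4 and 5 of Theorem \ref{reg} now provide bounds that are independent of $\gamma$ and $\alpha$.

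We claim that no monotone wave has $h=1+\epsilon$ when $\gamma$ is near $-2$. Otherwise we obtain, as a local limit, an even solution of \eqref{conf} with $\gamma=-2$, $\mu=4$, $\alpha=0$ and $\eta(0,1)=1+\epsilon$, which has $\eta_x\le0$ for $x>0$. The bounded harmonic functions $\eta-y$ and $\psi-\eta^2$ have boundary values that converge as $|x|\to\infty$. Hence $\eta_x,v\to0$. Integrating the second equation of \eqref{mom} over the image of $|x|<M$ and letting $M\to\infty$, we find that $P$ has integral zero along the bed. But $E(0)=0$, so $P=-U^2/2$ there. Thus $\psi-\eta^2$ has zero Cauchy data on $B$ and vanishes identically. This gives $\eta=1$ on $\Gamma$, a contradiction.

By connectedness, $h<1+\epsilon$ and $q\ge1$ on $\mathscr C$. Theorem \ref{main} gives $F(s)\to\infty$.
\end{proof}

The family above rescales the current together with the wave speed. For constant vorticity it is also natural to keep the current fixed, as in \cite{tp,vb}. Fix gravity $g$, the depth $d$ and an adverse vorticity $\omega\sqrt{g/d}$ with $\omega>0$, and let the wave speed vary. If $m$ is the mass flux, then $\alpha=gd^3/m^2$ and $\gamma=-\omega\sqrt{g/d}\,d^2/m$. So the parameters lie on the path
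\begin{equation}\label{path}
\gamma=-\omega\sqrt\alpha,\qquad0<\alpha<\alpha_*:=\frac4{4+\omega^2}.
\end{equation}
It ends at a point $p_*=(\gamma_*,\alpha_*)$ with $\alpha_*=1-\gamma_*^2/4$. We write $o$ for the critical laminar flow at $p_*$.

We use the degree modulo $2$ for smooth Fredholm maps of index zero \cite{smale,pr}. It assigns a number $\deg Z\in\mathbb Z_2$ to every compact, relatively open subset $Z$ of the zero set. This number is the parity of $\#Z$ if all points of $Z$ are nondegenerate. For a smooth family of maps over a compact interval, the slices of a compact, relatively open set of zeros all have the same degree.

\begin{theorem}\label{current}
For every $\omega>0$ there is a connected set $\mathscr K_\omega$, consisting of $o$ and of monotone waves with parameters \eqref{path}, such that $\inf_{\mathscr K_\omega}\min\{q,1/F\}=0$.
\end{theorem}
\begin{proof}
Regard $\mathcal F$ as a smooth function also of $p=(\gamma,\alpha)$, in the convex set $\mathcal P=\{0<\alpha<1-\gamma^2/4\}$. Let $\mathcal U_0$ be the component of its domain that contains $\{0\}\times\mathcal P$. By Theorem \ref{known}(a) and the continuity of the index, $\mathcal F_{(\phi,w)}$ is Fredholm of index zero on $\mathcal U_0$. Let $\mathscr M$ consist of $o$ and of the monotone waves in $\mathcal U_0$ over the path \eqref{path}. By Lemma \ref{sup} and Proposition \ref{cpt}, the subsets of $\mathscr M$ where $\min\{q,\alpha\}\ge\delta$ are compact. Let $\mathscr K_\omega$ be the component of $o$ in $\mathscr M$.

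If the theorem fails, then $\mathscr K_\omega$ is a compact component of the locally compact space $\mathscr M$. It therefore lies in a compact open subset $Z$ of $\mathscr M$. By Lemma \ref{open}, the slices $Z_\alpha$, $0<\alpha<\alpha_*$, all have the same degree. This degree is $0$, because $Z_\alpha$ is empty for small $\alpha$.

Fix a small $r>0$, and let $N_p$ be the set of monotone waves at $p$ with $\|(\phi,w)\|_{\mathcal X}\le r$. By Proposition \ref{cpt} and Lemma \ref{super}, $N_p$ shrinks to $o$ as $p\to p_*$, and so does $Z_\alpha$ as $\alpha\to\alpha_*$. Hence, for $p\in\mathcal P$ near $p_*$, the set $N_p$ avoids the sphere of radius $r$, and on the path it coincides with $Z_\alpha$. By Lemma \ref{open} and Proposition \ref{cpt}, $\deg N_p$ is constant for such $p$, so it equals $0$. But at $p=(\gamma_*,\alpha_*-\varepsilon)$ with $\varepsilon$ small, $N_p$ is a single nondegenerate point by Theorem \ref{known}(b) and Lemma \ref{open}. This is a contradiction.
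\end{proof}

\section{Overhanging Waves}

A wave \emph{overhangs} if $\xi_x<0$ somewhere on $\Gamma$. If a monotone wave does not overhang, then $\ell$ is nonincreasing and $U\ge0$ on $\cS$. For any monotone wave and $1<Y_0<h$, we integrate \eqref{mom} over the fluid above the level $Y_0$, using its right half for the first equation. This gives
\begin{align}
\int_{Y_0}^h(P+U^2)(0,Y)\,dY&=-\int_0^{\ell(Y_0)}(UV)(X,Y_0)\,dX,\label{hor}\\
\int_{-\ell(Y_0)}^{\ell(Y_0)}(P+V^2)(X,Y_0)\,dX&=\alpha\,\big|\Omega\cap\{Y>Y_0\}\big| .\label{ver}
\end{align}

\subsection{Tall waves under weak gravity}
In the next lemma the waves have been dilated, the crest is at the origin, and $\Theta_n$ is a positive multiple of $1-\Psi_n$.

\begin{lemma}\label{tall}
Let $\kappa\in\{0,1\}$ and $\bar q>0$, with $\bar q\ne1$ if $\kappa=1$. There is no sequence of non-overhanging monotone waves with amplitudes tending to infinity such that $\kappa\Theta_n\le1$ and
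\[
\Delta\Theta_n=\kappa\Theta_n-1\ \text{ in }\Omega_n,\qquad|\nabla\Theta_n|^2=q_n^2-2a_nY\ \text{ on }\cS_n,
\]
where $q_n\to\bar q$ and $0<a_n\to0$.
\end{lemma}
\begin{proof}
Suppose that there is such a sequence. In these variables gravity is $a_n$, and
\[
P=\tfrac12q_n^2-a_nY-\Theta_n+\tfrac\kappa2\Theta_n^2-\tfrac12|\nabla\Theta_n|^2 .
\]
Fix $T$, and let $p\in\Omega_n$ lie above $Y=-T$, at distance $\rho\le T$ from $\cS_n$. For large $n$ the disc $\mathcal B_\rho(p)$ misses the bed, and it touches $\cS_n$ at a point where the speed is at most $\bar q+1$. If $\kappa=0$, comparison with $(\rho^2-|\cdot-p|^2)/4$ gives $\rho\le2(\bar q+1)$. If $\kappa=1$, then $\Theta_n\le1$. So Lemma \ref{grad}(i), or the interior estimate when $\kappa=1$ and $\rho>1$, gives
\begin{equation}\label{bd}
\Theta_n+|\nabla\Theta_n|\le C\quad\text{for }Y\ge-T\text{ and }n\text{ large},
\end{equation}
with $C$ independent of $T$. Since $\Theta_n$ decreases in $X>0$, the right side of \eqref{hor} is bounded by $C\Theta_n(0,Y_0)$. Hence, in this range of heights,
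\begin{equation}\label{hor2}
\Big|\int_{Y_1}^{Y_2}(P+U^2)(0,Y)\,dY\Big|\le C .
\end{equation}

By Helly's theorem we may assume that the half-widths $\ell_n$ converge pointwise on $(-\infty,0)$ to a nonincreasing function with values in $[0,\infty]$. Let $L$ be the limit of this function at $-\infty$. Choose $t_n\to\infty$ so slowly that $a_nt_n\to0$, that \eqref{bd} and \eqref{hor2} hold for $Y\ge-2t_n$, and that $\ell_n(Y-t_n)\to L$ locally uniformly in $Y$. Extend $\Theta_n$ by zero. Along a subsequence, $\Theta_n(X,Y-t_n)$ converges locally uniformly to a bounded function $\Theta$ that vanishes for $|X|\ge L$. In $|X|<L$ the convergence is in $C^1_{\rm loc}$, and $\Delta\Theta=\kappa\Theta-1$.

If $L=0$, then $P+U^2\ge\bar q^2/2-o(1)$ on arbitrarily long segments of the axis, contrary to \eqref{hor2}.

If $L=\infty$, there is no bounded solution for $\kappa=0$, while $\Theta\equiv1$ for $\kappa=1$. Then $P+U^2\to(\bar q^2-1)/2\ne0$, again contrary to \eqref{hor2}.

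If $0<L<\infty$, the bounded solution of the Dirichlet problem in the strip is unique, so $\Theta=\Theta(X)$. The limiting pressure is then constant and $U=0$, so \eqref{hor2} forces $P=0$. At the level $-t_n$, the right side of \eqref{ver} is at most $2a_nt_n\ell_n(-t_n)\to0$. Dominated convergence gives $\int_{-L}^L\Theta'^2\,dX=0$. Thus $\Theta\equiv0$, which does not solve the equation.
\end{proof}

\subsection{Affine vorticity}
The next theorem concerns an example of \cite{cwz}, to which their main theorem applies. Let $\gamma(s)=-k^2s$. Then
\[
\psi_0=\frac{\sinh ky}{\sinh k},\qquad\mu=k^2\coth^2k,\qquad E_*=\frac{k^2}{\sinh^2k},\qquad\acr=\frac{k^3\cosh k}{\sinh^3k}.
\]
If $\cosh^2k<2$, then $q(s)\to0$ with $F$ bounded, by Theorem \ref{both}(a).

\begin{theorem}\label{affine}
There is $k_0$ such that, for $\gamma(s)=-k^2s$ with $k\ge k_0$, the curve $\mathscr C$ contains overhanging waves.
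\end{theorem}
\begin{proof}
Suppose that for some $k$ no wave on $\mathscr C$ overhangs. By Lemma \ref{pos}, $0<\Psi<1$. We have $\Delta U=k^2U$ and $U\ge0$ on $\partial\Omega$, so $U\ge0$ in $\Omega$. The right side of \eqref{hor} is therefore nonnegative, and \eqref{S0} gives
\[
S_0(\acr)\ge\int_1^{Y_0}\Big(\frac{E_*}2-\alpha(Y-1)\Big)dY\qquad\text{for }1<Y_0<h .
\]
If $\alpha_n\to0$ on $\mathscr C$, then Lemma \ref{axis} allows $Y_0=1+E_*/(4\alpha_n)$ for large $n$. The integral is then at least $E_*^2/(16\alpha_n)$, which is impossible. So $F$ is bounded, and $q(s)\to0$ by Theorem \ref{main}. Since $q^2=\mu>k^2$ at $o$, some wave on $\mathscr C$ has $q^2=k^2/2$.

Dilate this wave by the factor $k$ and move its crest to the origin. Then $\Delta\Theta=\Theta-1$, and $|\nabla\Theta|^2=\frac12-2aY$ on the surface, where $a=\alpha/k^3<\cosh k/\sinh^3k$. The new amplitude $T=k(h-1)$ satisfies $2aT=\mu/k^2-\frac12>\frac12$. If this happened for a sequence $k\to\infty$, we would have $a\to0$ and $T\to\infty$. This contradicts Lemma \ref{tall} with $\kappa=1$ and $\bar q^2=\frac12$.
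\end{proof}

\subsection{Constant vorticity}

\begin{theorem}\label{const}
There is $\omega_0$ such that, for every $\omega\ge\omega_0$, the set $\mathscr K_\omega$ contains overhanging waves.
\end{theorem}
\begin{proof}
Put $\delta=|\gamma|/\sqrt\mu\in(0,1)$. Dilate the wave by the factor $\delta$, and set $\Theta=\delta(1-\Psi)/\sqrt\mu$. The asymptotic depth is now $\delta$, and
\begin{equation}\label{scaled}
\begin{gathered}
\Delta\Theta=-1\ \text{ in }\Omega,\qquad\Theta=m:=\delta-\delta^2/2\ \text{ on }Y=0,\\
\Theta=0,\quad|\nabla\Theta|^2=1-2a(Y-\delta)\ \text{ on }\cS .
\end{gathered}
\end{equation}
On the path \eqref{path} we have $a=\delta/\omega^2$. In this proof $h$, $q$ and $\ell$ refer to the new variables.

\emph{Step 1: the height is bounded above.} By Lemma \ref{tall} with $\kappa=0$ and $\bar q=1$, there is an integer $n\ge2$ with the following property. No non-overhanging monotone solution of \eqref{scaled} has $h=n$ and $a\le1/(4n^2)$, whatever the value of $\delta\in(0,1)$. Let $\omega\ge\omega_0:=2n$, and suppose that no wave in $\mathscr K_\omega$ overhangs. Since $h<1$ at $o$, connectedness gives $h<n$ throughout $\mathscr K_\omega$. Hence $q^2\ge1-2an\ge\frac34$. By Theorem \ref{current}, $\mathscr K_\omega$ must contain a sequence with $\alpha\to0$, that is, with $\delta\to0$. We work along this sequence.

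\emph{Step 2: the height is bounded below.} By the maximum principle,
\begin{equation}\label{bar}
\Theta\le m(1-Y/h)+Y(h-Y)/2 .
\end{equation}
Equality holds at the crest, so $q\le m/h+h/2$. Therefore
\[
\frac{(h-\delta)(2-h-\delta)}{2h}\le1-q\le1-q^2=2a(h-\delta).
\]
This gives $h\ge(2-\delta)/(1+4a)$, and so $h\ge1$ for small $\delta$. On the bed, \eqref{bar} and the inequality $\Theta\ge m(1-Y/\delta)$ in the strip $0<Y<\delta$ give $-1\le\Theta_Y\le n/2$. Since $\nabla\Theta$ is harmonic, $|\nabla\Theta|\le n$ in $\Omega$.

\emph{Step 3: blow-up at the foot of the wave.} Let $r=\sqrt\delta$, so that $\delta<r<h$. Extend $\Theta$ by zero to the upper half-plane, and set
\[
\tilde\Theta(X,Y)=r^{-1}\Theta(\ell(r)+rX,\ rY).
\]
These functions are uniformly Lipschitz, and $0\le\tilde\Theta\le r+nY$ by \eqref{bar}. Because the waves do not overhang, $\tilde\Theta=0$ on the quadrant $\{X\ge0,\ Y\ge1\}$. In the sense of distributions in $Y>0$,
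\begin{equation}\label{meas}
\Delta\tilde\Theta=|\nabla\tilde\Theta|\,ds\big|_{\tilde\cS}-r\,\mathbf 1_{\tilde\Omega},
\end{equation}
where $\tilde\cS$ and $\tilde\Omega$ are the rescaled surface and domain.

A subsequence converges locally uniformly to a subharmonic function $\Theta_*$ with $0\le\Theta_*\le nY$, which vanishes on that quadrant. In particular $\Theta_*\le n$ for $X\ge0$. The Phragm\'en--Lindel\"of principle in the quadrant $\{X<0,\ Y>0\}$ allows linear growth, so $\Theta_*\le n$ there too. A bounded subharmonic function in a half-plane that vanishes on the boundary is nonpositive. Hence $\Theta_*\equiv0$.

On the other hand, $\tilde\cS$ is an unbounded curve through $(0,1)$, and $|\nabla\tilde\Theta|\ge\frac12$ on it. So the first term in \eqref{meas} has mass at least $\frac14$ in the disc of radius $\frac12$ about $(0,1)$. Testing \eqref{meas} with a cut-off function and passing to the limit gives $\Delta\Theta_*\ne0$. This contradiction completes the proof.
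\end{proof}

\appendix
\section{Two Gradient Estimates}

\begin{lemma}\label{grad}
Let $f\ge0$ be of class $C^1$ up to the boundary, with $|\Delta f|\le N$.
\begin{enumerate}
\item[(i)] If the domain is $\mathcal B_\rho(p)$ and $f(p^*)=0$ at a boundary point $p^*$, then
\[
\rho^{-1}f(p)+|\nabla f(p)|\le C\big(|\nabla f(p^*)|+N\rho\big).
\]
\item[(ii)] If the domain is a half-disc $D_\rho$ with center $z_0$ and $f=0$ on its diameter, then
\[
\sup_{D_{\rho/2}}|\nabla f|\le C\big(|\nabla f(z_0)|+N\rho\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In case (ii), first extend $f$ oddly to the disc. Write $f=f_1+f_2$, where $f_1$ is harmonic and $f_2$ vanishes on the circle. Then $\rho^{-1}|f_2|+|\nabla f_2|\le CN\rho$, and $f_1\ge0$ in the original domain. In case (i), Harnack's inequality along the radius to $p^*$ gives $f_1(p)\le2\rho|\nabla f_1(p^*)|$, and also $|\nabla f_1(p)|\le2f_1(p)/\rho$. In case (ii), let $\vartheta$ be the angle measured from the diameter, and put $I=\rho^{-1}\int_0^\pi f_1\sin\vartheta\,d\vartheta$, the integral being taken over the semicircle. Poisson's formula gives $|\nabla f_1(z_0)|=2I/\pi$ and $|\nabla f_1|\le CI$ in $D_{\rho/2}$.
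\end{proof}

\end{document}
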